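\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\half}{\tfrac12}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
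\DeclareMathOperator{\Sym}{Sym}

\title[Twisted central $L$-values on $\GL_n$]{Twisted central $L$-values and the determination of cusp forms on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over a number field containing an imaginary quadratic field, the cohomological cuspidal representations of $\GL_n$ of a given parity are determined by the central $L$-values of their twists by Hecke characters, for every $n$. In fact the central values of distinct representations are algebraically independent functions of the twisting character.
\end{abstract}

\maketitle

\section{Introduction.}\label{intro}

A cuspidal automorphic representation $\pi$ of $\GL_n$ defines a function $\eta\mapsto L(\half,\pi\otimes\eta)$ on Hecke characters. Luo and Ramakrishnan \cite{LR} asked to what extent such {\it central values} characterize an automorphic form, and showed that they determine a holomorphic newform. Their theorem has been extended to $\GL_2$ over number fields (see \cite{Li}) and to $\GL_3$ (see \cite{ChD}, \cite{MS}, \cite{KL}). These proofs evaluate an average of $L$-values, which is out of reach when $n$ is large. Even the existence of a non-zero twist has been obtained by averaging only for $n\le 4$ (see \cite{Ro}, \cite{BR}, \cite{Luo}, \cite{RY}). In higher rank there are non-vanishing theorems proved $p$-adically, under hypotheses that include ordinarity at $p$ (see \cite{Ei}, \cite{DJR}, \cite{Ja}).

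We answer the question of Luo and Ramakrishnan in every rank, for cohomological representations of a given parity over a field $F$ that contains an imaginary quadratic field. Let $\pi_1,\ldots,\pi_m$ be distinct such representations, of arbitrary ranks. Fix a Hecke character $\psi$ whose infinity type dominates theirs, in a sense made precise in Section \ref{indep}. We prove there that {\it no non-zero polynomial relation holds among the numbers $L(\half,\pi_i\otimes\psi\eta)$ for all characters $\eta$ of finite order}. No self-duality or ordinarity is assumed, and there is no condition at any finite place.

The proof passes $p$-adically from the central point to the region of absolute convergence, where the Euler factors can be read off. As a way of proving non-vanishing, this idea goes back to Greenberg \cite{Gr}. We obtain the required interpolation (Section \ref{interp}) by viewing the Godement--Jacquet integral as a period of an Eisenstein class for the group of linear automorphisms of $M_n(F)$. The differential forms that we use (Section \ref{theta}) are essentially those of Bergeron, Charollois and Garc\'{\i}a \cite{BCG}. Following Sczech \cite{Sc} and Colmez, they expressed the periods of these forms by Kronecker series, whose $p$-adic properties are due to Katz \cite{Ka}. For $n=1$ the interpolation is known, see \cite{CS}, \cite{KS}, \cite{Fl}. The preprint \cite{EK} applies Eisenstein--Kronecker classes to Rankin--Selberg $L$-functions of ordinary representations.

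\subsection{Notation.}\label{notation}
The following objects are fixed once and for all:
$$\begin{array}{lll}
K & : & \mbox{an imaginary quadratic subfield of $\C$, with ring of integers $\OO$}\\
F & : & \mbox{an extension of $K$ of finite degree $d$, with adele ring $\A$}\\
\Sigma & : & \mbox{the set of $K$-embeddings $F\hookrightarrow\C$, so that $F_\infty=\C^\Sigma$}\\
p & : & \mbox{a prime that splits in $K$ as $\p\overline\p$, so that $K_\p=\Q_p$}\\
e & : & \mbox{the standard character of $\A_\Q/\Q$, composed with traces as needed}\\
\cR & : & \mbox{the ring of integers of the completion of $\Q_p^{\rm nr}$.}
\end{array}$$
We identify the fields $\C$ and $\C_p$ by an isomorphism that induces the place $\p$ on $K$. Hecke characters of $K$ are viewed as characters of $F$ through the norm. `Almost all' means all but finitely many.
\smallskip

Cuspidal representations $\pi$ of $\GL_n(\A)$ are taken to be unitary. We write $\tilde\pi$ for the contragredient and $\omega_\pi$ for the central character. The function $L(s,\pi)$ is the Euler product over the finite places, and a superscript indicates places that are omitted.

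We call $\pi$ {\it cohomological} if each $\pi_\sigma$, $\sigma\in\Sigma$, is induced from characters
$$z\mapsto (z/|z|)^{2a_{\sigma,i}},\qquad a_{\sigma,1}>\cdots>a_{\sigma,n},$$
where the $2a_{\sigma,i}$ are integers, all of one parity. This is the {\it parity} of $\pi$. By the purity lemma \cite[Lemme 4.9]{Cl}, these are exactly the unitary normalizations of the regular algebraic cuspidal representations. We call $\pi$ {\it positive} if moreover all the $2a_{\sigma,i}$ are odd and positive.

\section{Theta forms and \texorpdfstring{$p$}{p}-adic measures.}\label{theta}

\subsection{Hecke characters and measures.}\label{measures}

Let $k\ge0$ be an integer. By a {\it character of type $k$} we mean a Hecke character $\chi$ of $K$, unramified outside $\p$, with $\chi_\infty(z)=z^k$. Those of type $0$ have finite order. If $\#\OO^\times$ divides $k$, there is an everywhere unramified character of type $k$ (see for instance \cite[Lemma 1]{KK}). A character $\chi$ of type $k$ gives a continuous $\C_p$-valued character $\hat\chi(x)=\chi(x)x_\p^k$ of
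$$\cG=K^\times\backslash\A_{K,f}^\times\big/\prod_{{\mathfrak l}\ne\p}\OO_{\mathfrak l}^\times\cong\Delta\times\Z_p,$$
where $\Delta$ is finite. The characters of $\cG$ with a given restriction to $\Delta$ form a {\it branch}. Every branch contains infinitely many characters $\chi_0$ of type $0$. It also contains characters $\chi_0\chi_1^{j\#\Delta}$ of arbitrarily large type, where $\chi_1$ is unramified of positive type.

A {\it measure} on a profinite space will always mean a finite $\C_p$-linear combination of $\cR$-valued measures. On each branch, a measure on $\cG$ is given by an element of $\Lambda=\C_p\otimes_\cR\cR[[T]]$.

\begin{lemma}\label{zeros}
A measure on $\cG$ that vanishes at infinitely many characters of a branch vanishes on the whole branch.
\end{lemma}
\begin{proof}
A non-zero element of $\Lambda$ can be written as $\sum c_ig_i$ with $g_i\in\cR[[T]]$ linearly independent modulo $p$. If we scale so that $\max|c_i|=1$, its reduction is non-zero. By Weierstrass preparation it has finitely many zeros in the open unit disc.
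\end{proof}

\subsection{Preliminary lemmas.}

For integers $a,b\ge0$ and $z\in\C\smallsetminus\OO$, consider the Kronecker series
$$E_{a,b}(z)=\int_0^\infty\sum_{w\in z+\OO}\overline w^{\,a+b+1}\,t^a\exp(-t|w|^2)\,dt .$$
By Poisson summation the integrand decays rapidly as $t\to0$. So $E_{a,b}$ is smooth, and $\partial_zE_{a,b}=-E_{a+1,b}$. We regard $\Q_p/\Z_p$ as the $\p$-primary part of $K/\OO$. For a Schwartz function $f$ on a $\Q_p$-vector space, we define a function on the dual space by $\check f(x)=\int f(y)e(-\langle x,y\rangle)\,dy$.

The first lemma is a form of the results of \cite{Ka}. We include a proof.

\begin{lemma}\label{kronecker}
There is an $\Omega\in\C_p^\times$ with the following property. Let $x\in K/\OO$ be non-zero with annihilator prime to $\p$, and let $b\ge0$. Then there is a measure $\mu$ on $\Z_p$ such that
$$\sum_{t\in\Q_p/\Z_p}\check f(t)\,E_{a,b}(x+t)=\int f(y)(\Omega y)^a\,d\mu(y)$$
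for all $a\ge0$ and all locally constant functions $f$ on $\Z_p$.
\end{lemma}
\begin{proof}
Put $E=E_{0,0}$. Integration by parts in $t$ shows that $\partial_{\overline z}E$ is a non-zero constant, and that $\partial_{\overline z}E_{0,b}=bE_{0,b-1}$ for $b\ge1$. Near $0$ the function $E_{0,b}(z)-\overline z^{\,b}/z$ is smooth. By induction on $b$ we get $E_{0,b}=Q_b(E)$, where $Q_b$ is a polynomial with coefficients in $\C[\wp,\wp']$. Likewise $E'=\partial_zE$ lies in $\C[\wp,\wp']$.

The elliptic curve $\C/\OO$ has good ordinary reduction over a finite extension of $\cR$. Its formal group is isomorphic to $\widehat{\mathbb G}_m$ and has torsion subgroup $\Q_p/\Z_p$. Choose the isomorphism so that $t$ has parameter $T=e(t)-1$. Then $-\partial_z=\Omega(1+T)\,d/dT$ for a constant $\Omega\ne0$. The point $x$ does not reduce to the origin. Hence an elliptic function $r$ with poles in $\Q_p/\Z_p$ has an expansion $r_x(T)\in\Lambda$ around $x$.

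Let $\alpha$ generate a positive power of $\p$ and satisfy $\alpha x=x$. The function $r(z)=\overline\alpha E(z)-E(\alpha z)$ is killed by $\partial_{\overline z}$, so it is an elliptic function of the kind just described. As $\overline\alpha$ is a $\p$-adic unit and $\alpha^j\to0$, the series
$$B(T)=E(x)+\sum_{j\ge0}\overline\alpha^{\,-j-1}\Big(r_x\big((1+T)^{\alpha^j}-1\big)-r_x(0)\Big)$$
defines an element of $\Lambda$. (Write $r_x$ as a combination of elements of $\cR[[T]]$, and use the $(p,T)$-adic topology.) At $T=e(t)-1$ the sum telescopes, and gives $B(e(t)-1)=E(x+t)$. The differentiated sum also telescopes, and gives $\partial_zB=E'_x$.

It follows that $E_{a,b}(x+t)$ is the value of $(-\partial_z)^aQ_b(B)\in\Lambda$ at $e(t)-1$, the coefficients of $Q_b$ being expanded around $x$. Define $\mu$ by $Q_b(B)=\int(1+T)^yd\mu(y)$. Then $E_{a,b}(x+t)=\int e(ty)(\Omega y)^ad\mu(y)$, and Fourier inversion gives the result.
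\end{proof}

Now let $V$ be a $K$-vector space of dimension $N$, and let $\cS$ be the cone of positive definite Hermitian forms $h$ on $V_\C=V\otimes_K\C$. For $v\in V_\C$, consider the map
$$\xi\colon\cS\longrightarrow V_\C^*,\qquad h\mapsto h(\cdot,v).$$
Let $d\xi$ be the pull-back of a fixed non-zero translation invariant holomorphic $N$-form on $V_\C^*$. Given a Schwartz function $\varphi$ on $V\otimes_K\A_{K,f}$ and a polynomial $R(\xi,\overline v)$, possibly vector valued, we set
$$\Theta(\varphi,R)=\sum_{v\in V}\varphi(v)\exp(-h(v,v))\,R(\xi,\overline v)\,d\xi .$$
Since $h(v,v)=\langle\xi,v\rangle$, each term is the pull-back of a holomorphic form of top degree on $V_\C^*$. Thus $\Theta(\varphi,R)$ is a closed $N$-form on $\cS$.

To a $K$-basis $\ell=(\ell_1,\ldots,\ell_N)$ of $V^*$ we attach the cone
$$c(\ell)=\Big\{h_t=\sum t_i|\ell_i|^2\ \Big|\ t_1,\ldots,t_N>0\Big\}\subset\cS .$$

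\begin{lemma}\label{cone}
Let $\varphi^\p$ be a Schwartz function on the finite adeles of $V$ away from $\p$. Suppose that no $\ell_i$ has a zero on its support. Fix a polynomial $R$ and a compact open set $B\subset V_\p^*$. Then there is a measure $\mu$ on $B$ such that
$$\int_{c(\ell)}\Theta\big(\varphi^\p\otimes\check f,\ P(\xi)R\big)=\int_Bf(y)P(\Omega y)\,d\mu(y)$$
for all locally constant $f$ on $B$ and all polynomials $P$ on $V_\C^*$.
\end{lemma}
\begin{proof}
Use the coordinates $v_i=\ell_i(v)$ on $V$ and the dual coordinates on $V^*$. Dividing the $\ell_i$ by a positive integer does not change the cone. We may therefore assume that $B\subset\Z_p^N$, and that $\varphi^\p$ is a combination of characteristic functions of points $(x_1,\ldots,x_N)\in(K/\OO)^N$ with each $x_i$ as in Lemma \ref{kronecker}.

On the cone we have $\xi_i=t_i\overline v_i$, and $d\xi$ is a constant multiple of $\prod\overline v_i\,dt_i$. Hence a monomial $\prod\xi_i^{a_i}\overline v_i^{\,b_i}$ and a coset $z+\OO^N$ contribute that constant times $\prod E_{a_i,b_i}(z_i)$. Apply Lemma \ref{kronecker} in each variable. For each point $(x_i)$ and each $(b_i)$, this replaces $\xi$ by $\Omega y$ and integrates against $f$ times a product measure. That measure depends neither on $f$ nor on $(a_i)$, and the lemma follows.
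\end{proof}

We say that $\varphi$ is {\it adapted} to $\ell$ if two conditions hold. First, all $\ell_i(v)$ are non-zero whenever $v\in V$ and $\varphi(v)\ne0$. Secondly, all $y_i$ are non-zero whenever the Fourier transform of $\varphi$ is non-zero at $\sum y_i\ell_i\in V^*$.

\begin{lemma}\label{decay}
Let $\varphi$ be adapted to $\ell$, and let $C\ge1$. There is a $c>0$ such that, for $C^{-1}h_t\le h\le Ch_t$, the coefficients of $\Theta(\varphi,R)$ in linear coordinates on $\cS$ are $O(\exp(-c\|t\|))$. Here $\|t\|=\max_i\max(t_i,t_i^{-1})$.
\end{lemma}
\begin{proof}
The vectors $v$ that occur lie in a lattice, so the $|\ell_i(v)|$ are bounded below. Hence $h(v,v)\gg\max t_i+|v|^2/\|t\|$, and the coefficients are $O(\|t\|^A\exp(-c\max t_i))$ for some $A$ and $c>0$. Poisson summation replaces $\varphi$ by its Fourier transform and $h$ by a multiple of the dual form, which is comparable to $\sum|y_i|^2/t_i$. The same argument then gives the bound $O(\|t\|^A\exp(-c\max t_i^{-1}))$. Take the better of the two bounds.
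\end{proof}

\section{Interpolation of standard \texorpdfstring{$L$}{L}-values.}\label{interp}

In this section $\pi$ is a positive cuspidal representation of $G(\A)$, where $G=\GL_n$. We take $V=M_n(F)$, so that $N=n^2d$. We identify $V^*$ with $V$ through $\Tr=\Tr_{F/K}\circ\,\mathrm{tr}$, and we put $\nu=\Nm_{F/K}\circ\det$. We shall define an integral $Z(\chi)$ and evaluate it in two ways.

\subsection{The cycles attached to \texorpdfstring{$\pi$}{pi}.}\label{cycles}

Let $\cP\subset M_n(F_\infty)$ be the cone of positive definite Hermitian matrices, on which $g\in G(F_\infty)$ acts by $P\mapsto gPg^*$. The space $\cX=\cP/\R_{>0}$ has dimension $N-1$.

Let $U\subset G(\widehat\OO_F)$ be the principal congruence subgroup of level $M$. Here $M\ge3$ is an integer divisible by $p$, chosen so that $\pi$ has a non-zero $U$-fixed vector. Choose representatives $\delta_i$ for $G(F)\backslash G(\A_f)/U$ that are trivial at the places dividing $M$, and put $\Gamma_i=G(F)\cap\delta_iU\delta_i^{-1}$. Then $\nu(\Gamma_i)=1$, and $\Gamma_i$ acts freely on $\cX$.

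Positivity of $\pi$ says that for each $\sigma$ the numbers $a_{\sigma,i}-n+i-\half$ are non-negative integers, non-increasing in $i$. Let $\rho$ be the irreducible polynomial representation of $G(F_\infty)$ with these highest weights. Let $W$ be the space of the representation
$$\tau(g)=\nu(g)^n\,\rho(g)\otimes\rho(g^*)^{-1}.$$
The infinitesimal character of $\tau$ at $\sigma$ is given by the pairs $(\frac n2+a_{\sigma,i},\frac n2-a_{\sigma,i})$. This is also the infinitesimal character of $\Pi=\pi\otimes|\det|^{n/2}$.

By \cite[Lemme 3.14]{Cl}, the Lie algebra cohomology of $\Pi_\infty\otimes W^*$ relative to the stabilizer of $1\in\cX$ is non-zero. By Poincar\'e duality \cite[Ch.~I]{BW}, there are cocycles $c_1$ for $\tilde\Pi_\infty\otimes W$ and $c_2$ for $\Pi_\infty\otimes W^*$, of degrees adding up to $N-1$, with
\begin{equation}\label{duality}
\langle c_2\wedge c_1\rangle\ne0 .
\end{equation}
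We choose them depending only on $\pi_\infty$. We also choose factorizable $U$-fixed vectors $f_1\in\tilde\Pi_f$ and $f_2\in\Pi_f$ with $\langle f_1,f_2\rangle=1$. These data give closed $G(F)$-equivariant forms $\omega_1$ and $\omega_2$ on $\cX\times G(\A_f)/U$, with values in $W$ and $W^*$ respectively. Being cuspidal, they decrease rapidly.

The inclusion of compactly supported forms into rapidly decreasing forms is a quasi-isomorphism \cite[Theorem 5.2]{Bo}. So on each manifold $Y_{ij}=(\Gamma_i\times\Gamma_j)\backslash\cX^2$ there is a finite $(N-1)$-cycle $C_{ij}$, with coefficients in $\End(W)^*$, such that
\begin{equation}\label{cycle}
\int_{Y_{ij}}\omega_2\wedge\beta\wedge\omega_1=\int_{C_{ij}}\beta
\end{equation}
for every closed $\End(W)$-valued $(N-1)$-form $\beta$ of moderate growth. Here $\omega_1$ lives on the first factor and $\omega_2$ on the second. We take $C_{ij}$ to be simplicial for a smooth triangulation of $Y_{ij}$.

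Finally we choose a prime $\fr\nmid M$ of $K$, unramified over $\Q$, at which all the $\delta_i^{\pm1}$ are integral. We require that $\Nm\fr$ exceed the number of vertices of every $C_{ij}$. Let $\varpi$ be a uniformizer at $\fr$.

\subsection{The integral \texorpdfstring{$Z(\chi)$}{Z(chi)}.}

A pair $(P,Q)\in\cP^2$ defines the Hermitian form
$$h_{P,Q}(X,X)=\Tr(QX^*P^{-1}X)$$
on $V_\C$, for which $\xi=QX^*P^{-1}$. This gives a map to $\cS$ from $D=\cP^2/\R_{>0}$, the quotient by the diagonal action. The map is equivariant if $(g_1,g_2)$ acts on $V_\C$ by $X\mapsto g_1Xg_2^{-1}$. Representing points of $\cX$ by matrices with $\nu=1$, we identify $\cX^2\times\R_{>0}$ with $D$ by $(P,Q,r)\mapsto(P,rQ)$. Note that $h_{P,rQ}=r\,h_{P,Q}$.

Consider the $\End(W)$-valued form
$$\phi_k(X)=\exp(-h(X,X))\,\nu(\xi)^k\,\big(\rho(\xi)\otimes\rho(X^*)\big)\,d\xi$$
on $\cS$. Under $(g_1,g_2)$ the matrix $\xi$ becomes $g_2\xi g_1^{-1}$, and $d\xi$ is multiplied by $\nu(g_1^{-1}g_2)^n$. Therefore
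\begin{equation}\label{equiv}
(g_1,g_2)^*\phi_k(g_1Xg_2^{-1})=\nu(g_1^{-1}g_2)^k\,\tau(g_2)\,\phi_k(X)\,\tau(g_1)^{-1}.
\end{equation}

Let $\chi$ be a character of type $k$. Put $L=M_n(\OO_F)$, and let $f_\chi(y)=\chi_\p(\nu y){\bf 1}_{U_\p}(y)$. We define a Schwartz function $\varphi_\chi$ by its components at the primes $\mathfrak l$ of $K$:
$$\varphi_{\chi,\mathfrak l}=\left\{\begin{array}{ll}
\check f_\chi & \mbox{for }{\mathfrak l}=\p,\\
{\bf 1}_{U_{\mathfrak l}} & \mbox{for }{\mathfrak l}\mid M,\ {\mathfrak l}\ne\p,\\
{\bf 1}_{L_\fr}-(\Nm\fr)^N\,{\bf 1}_{\fr L_\fr} & \mbox{for }{\mathfrak l}=\fr,\\
{\bf 1}_{L_{\mathfrak l}} & \mbox{otherwise.}
\end{array}\right.$$
The component at $\fr$ is a smoothing of the kind customary for Eisenstein cocycles, cf.\ \cite{CDa}, \cite{BCG}. For $g_1,g_2\in G(\A_f)$ put
$$\Theta_\chi(g_1,g_2)=\chi\big(\nu(g_1^{-1}g_2)\big)\sum_{X\in V}\varphi_\chi(g_1^{-1}Xg_2)\,\phi_k(X).$$
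This is right invariant under $U^2$. By \eqref{equiv} it is equivariant under $G(F)^2$, for a coefficient system $\End(W)$ that does {\it not} depend on $\chi$. We define
$$Z(\chi)=\sum_{i,j}\int_{Y_{ij}\times\R_{>0}}\omega_2\wedge\Theta_\chi(\delta_i,\delta_j)\wedge\omega_1 .$$
Both $\varphi_\chi$ and its Fourier transform vanish at $0$. So $\Theta_\chi$ decays faster than any power of $r^{\pm1}$, with constants of moderate growth on $\cX^2$. Hence the integral converges, and the integral of $\Theta_\chi$ along $\R_{>0}$ is a closed form to which \eqref{cycle} applies.

\begin{prop}\label{padic}
There is a measure $\mu$ on $\cG$ such that $Z(\chi)=\Omega^{ndk}\mu(\hat\chi)$ for every $k\ge0$ and every character $\chi$ of type $k$.
\end{prop}
\begin{proof}
We shall deform $C_{ij}\times\R_{>0}$ into a finite sum of cones $c(\ell)$ that is independent of $\chi$, and then apply Lemma \ref{cone}.

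Fix $i$ and $j$, and let $L^*\subset V^*$ be the $\OO$-dual of $L$. The component of $\varphi_\chi$ at $\fr$ equals $-\sum_{y_0}e(y_0(X)/\varpi){\bf 1}_{L_\fr}(X)$, where $y_0$ runs over the non-zero elements of $L^*/\fr L^*$. We treat each $y_0$ separately. Let $\varphi$ be the corresponding summand of $X\mapsto\varphi_\chi(\delta_i^{-1}X\delta_j)$, and put $\Theta=\sum_X\varphi(X)\phi_k(X)$. This closed form on $\cS$ is equivariant under the subgroup $\Gamma\subset\Gamma_i\times\Gamma_j$ that acts trivially on $L/\fr L$. Let $C$ be the inverse image of $C_{ij}$ in $\Gamma\backslash\cX^2$. Up to the index of $\Gamma$, the quantity to be computed is $\int_{C\times\R_{>0}}\Theta$.
\smallskip

\noindent{\it Choice of the cones:} To each vertex $x$ of $C_{ij}$ we assign an element $\ell_x\in L^*$ such that:
\begin{itemize}
\item[(a)] $\ell_x(1)\equiv1$ modulo $\overline\p$, where $1\in L$ is the identity matrix;
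\item[(b)] any $N$ members of the family formed by $y_0$ and the $\ell_x$ are linearly independent modulo $\fr$.
\end{itemize}
For (b), take coordinates modulo $\fr$ in which $y_0=(0,\ldots,0,1)$. Then let $\ell_x$ reduce to $(1,s_x,\ldots,s_x^{N-1})$ with distinct $s_x\in\OO/\fr$, which is possible by the choice of $\fr$. The Chinese remainder theorem allows us to impose (a) as well.

Choose one lift $\tilde x\in\cX^2$ of each $x$, and attach $\gamma\ell_x$ to the vertex $\gamma\tilde x$ for $\gamma\in\Gamma$. Do the same, with the same $\ell_x$, for each of the other $\Gamma$-orbits above $x$. The group $\Gamma$ acts trivially modulo $\overline\p\fr$, and the $N$ vertices of a simplex of $C$ lie above distinct vertices of $C_{ij}$. Hence each such simplex, lifted to $\cX^2$, receives a basis $\ell=(\ell_1,\ldots,\ell_N)$ of $V^*$.

By (a), the $\ell_a$ take unit values at $\overline\p$ on the support of $\varphi$. The Fourier transform of $\varphi$ is supported at $\fr$ on $\pm\varpi^{-1}(y_0+\fr L^*_\fr)$, and by (b) all coordinates in the basis $\ell$ are non-zero there. So $\varphi$ is adapted to $\ell$.
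\smallskip

\noindent{\it The deformation:} Let $u\mapsto s(u)\in\cS$ parametrize the image of a simplex of $C$, where $u=(u_1,\ldots,u_N)$ are barycentric coordinates. For $0<\epsilon\le1$ put
$$s_\epsilon(u)=\epsilon\,s(u)+(1-\epsilon)\sum_a u_a|\ell_a|^2\in\cS .$$
These maps are compatible with faces and with the action of $\Gamma$. The form $r\,s_\epsilon(u)$ is comparable, uniformly in $r$, $u$ and $\epsilon$, to $h_t$ with $t_a=r(\epsilon+(1-\epsilon)u_a)$. Here $\max t_a\ge r/N$ and $\min t_a\le r$. By Lemma \ref{decay}, the pull-back of $\Theta$ under $(\epsilon,u,r)\mapsto r\,s_\epsilon(u)$ is uniformly $O(\exp(-c(r+r^{-1})))$ for some $c>0$.

By Stokes' theorem, $\int_{C\times\R_{>0}}\Theta$ is therefore unchanged when every $s$ is replaced by $s_\epsilon$. By dominated convergence we may let $\epsilon\to0$. The limit is a finite sum of integrals $\int_{c(\ell)}\Theta$, each contracted with an element of $\End(W)^*$.
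\smallskip

Neither these data nor the components of $\varphi$ away from $\p$ depend on $\chi$. Apply Lemma \ref{cone} with $P=\nu^k$, which is homogeneous of degree $ndk$. We obtain measures $\mu_{ij}$ on $U_\p$ such that
$$Z(\chi)=\Omega^{ndk}\sum_{i,j}\chi\big(\nu(\delta_i^{-1}\delta_j)\big)\int_{U_\p}\chi_\p(\nu y)\,\nu(y)^k\,d\mu_{ij}(y).$$
Let $\mu$ be the sum of the images of the $\mu_{ij}$ under the maps $y\mapsto\nu(\delta_i^{-1}\delta_j)\nu(y)\in\cG$.
\end{proof}

\subsection{Relation with the \texorpdfstring{$L$}{L}-function.}

We recall the local theory of \cite{GJ} and \cite{Jac}. Let $c$ be a matrix coefficient of $\pi_v$, and let $\Phi$ be a Schwartz function on $M_n(F_v)$. If $v\mid\infty$, take $\Phi$ to be a polynomial times the Gaussian. The integral
$$\zeta(\Phi,c,s)=\int_{G(F_v)}\Phi(g)c(g)|\det g|^{s+(n-1)/2}\,dg$$
is an entire multiple of $L(s,\pi_v)$, and equals $L(s,\pi_v)$ for unramified data. It satisfies $\zeta(\widehat\Phi,c^\vee,1-s)=\gamma(s,\pi_v)\zeta(\Phi,c,s)$, where $c^\vee(g)=c(g^{-1})$ and
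$$\gamma(s,\pi_v)=\varepsilon(s,\pi_v)L(1-s,\tilde\pi_v)/L(s,\pi_v).$$
Since $\pi_v$ is unitary and generic, $L(s,\pi_v)$ has no pole for $\mathrm{Re}\,s\ge\half$, cf.\ \cite{JS}, \cite{BR}.

\begin{prop}\label{complex}
There are constants $A(k)$ depending only on $\pi_\infty$, and a measure $\cE$ on $\cG$, such that
$$Z(\chi)=A(k)\,\cE(\hat\chi)\,L^\p(\half,\tilde\pi\otimes\chi^{-1})$$
for every $k\ge0$ and every $\chi$ of type $k$. We have $\cE(\hat\chi)\ne0$ if $k\ne n$, and $A(k)\ne0$ for all large $k$.
\end{prop}
\begin{proof}
Using \eqref{equiv}, write $Z(\chi)$ as an integral over $(G(F)\backslash G(\A))^2/\R_{>0}$. The integrand is a finite sum of terms
$$\chi\big(\nu(g_1^{-1}g_2)\big)\,F_1(g_1)F_2(g_2)\sum_{X\in V}(\Phi_\infty\otimes\varphi_\chi)(g_1^{-1}Xg_2).$$
Here $F_1\in\tilde\Pi$ and $F_2\in\Pi$ are coefficients of $c_1\otimes f_1$ and $c_2\otimes f_2$. The function $\Phi_\infty$ is a coefficient of $\phi_k$ at the point $P=Q=1$.

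Insert the factor $|\det g_1^{-1}g_2|^s$. The result $Z(\chi,s)$ is entire in $s$. Because of the component of $\varphi_\chi$ at $\overline\p$, only invertible $X$ contribute. For large $\mathrm{Re}\,s$ the integral therefore unfolds to a sum of integrals
$$\int_{G(\A)}(\Phi_\infty\otimes\varphi_\chi)(g)\,\langle F_1,\Pi(g)F_2\rangle\,\chi(\nu g)\,|\det g|^s\,dg .$$
These are products of local integrals $\zeta$ for $\pi\otimes\chi$ at $s+\half$, and they all have the same finite part. Let $Z_\infty(k,s)$ be the sum of their archimedean parts. It depends only on $\pi_\infty$, $k$ and $s$, and it is holomorphic at $s=0$.

At the places $v\mid M$ not above $\p$ the local integral is a volume. At the places above $\p$ the same is true of the dual integral, since the Fourier transform of $\check f_\chi$ is a fixed multiple of $f_\chi$. Put
$$e_\fr(\chi,s)=1-(\Nm\fr)^{N/2-nds}\,\omega_\pi(\varpi)\chi(\varpi)^{nd}.$$
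Then, with a constant $C\ne0$ independent of $\chi$,
$$Z(\chi,s)=C\,Z_\infty(k,s)\,e_\fr(\chi,s)\,L^M(s+\half,\pi\otimes\chi)\prod_{v\mid\p}\gamma(s+\half,\pi_v\otimes\chi_v)^{-1}.$$
Apply the global functional equation and set $s=0$. This gives the stated formula, with
\begin{align*}
A(k)&=Z_\infty(k,0)\,\gamma(\half,\pi_\infty\otimes\chi_\infty),\\
\cE(\hat\chi)&=C\,e_\fr(\chi,0)\prod_{v\mid M,\ v\nmid\p}\frac{\varepsilon(\half,\pi_v\otimes\chi_v)}{L(\half,\pi_v\otimes\chi_v)} .
\end{align*}
The last expression is a Laurent polynomial in the values of $\chi$ at finitely many primes other than $\p$. It is thus given by a measure of finite support. It is non-zero for $k\ne n$, because $|1-e_\fr(\chi,0)|=(\Nm\fr)^{nd(n-k)/2}$.

The archimedean $\gamma$-factor is a non-zero multiple of $\prod\Gamma(a_{\sigma,i}+\half)/\Gamma(a_{\sigma,i}+k+\half)$. It remains to show that $Z_\infty(k,0)\ne0$ for large $k$.

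At $P=Q=1$ and $X=g$ we have $\xi=g^*$. So $k$ enters the integrand only through $\nu(g^*)^k\nu(g)^k$. The integrand is the density of a form of top degree on $D$, and hence depends only on $Q=gg^*$. Thus
$$Z_\infty(k,0)=\int_\cP\nu(Q)^k\exp(-\Tr Q)\,m(Q)\,dQ,$$
where $dQ$ is Lebesgue measure and $m$ is continuous, homogeneous and independent of $k$. Matrix coefficients of $\pi_\infty$ are bounded. So on the slice $\Tr Q=nd$ the function $m$ is bounded by a negative power of $\nu(Q)$.

At $P=Q=X=1$ the endomorphism $\rho(\xi)\otimes\rho(X^*)$ is the identity, and $d\xi$ is a non-zero multiple of the exterior product of the entries of $dQ-dP$. This form vanishes on vectors tangent to the diagonal $P=Q$, and is a volume form on the normal space. Hence $m(1)$ is a non-zero multiple of \eqref{duality}.

Now integrate along the rays of $\cP$, which gives a non-zero value of the gamma function. On the slice we have $\nu(Q)\le1$, with equality only at $Q=1$. As $k\to\infty$, the quotient $\int\nu^km\big/\!\int\nu^k$ of integrals over the slice therefore tends to $m(1)\ne0$.
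\end{proof}

\begin{theorem}\label{interpolation}
Let $\pi$ be a positive cuspidal representation of $\GL_n(\A)$. There is a quotient $\cL_\pi$ of two measures on $\cG$, whose denominator vanishes at no character of type $k\ne n$, such that
$$\cL_\pi(\hat\chi)=B_k\,L^\p(\half,\tilde\pi\otimes\chi^{-1})$$
for every $\chi$ of type $k\ne n$. The constants $B_k$ depend only on $\pi_\infty$. They satisfy $B_0=1$, and $B_k\ne0$ for all large $k$.

Moreover $L(\half,\pi\otimes\chi)\ne0$ for almost all $\chi$ of type $0$.
\end{theorem}
\begin{proof}
Take $\chi=\chi_0\chi_1^{j\#\Delta}$ on a given branch, as in \ref{measures}, with $j$ large. The Euler product $L(\half,\pi\otimes\chi)$ converges absolutely. The factors $\gamma(\half,\pi_v\otimes\chi_v)$ for $v\mid\p$ are finite and non-zero, being values of fixed non-zero rational functions at points that tend to $0$. By the functional equation, $L^\p(\half,\tilde\pi\otimes\chi^{-1})\ne0$. So $Z(\chi)\ne0$ by Proposition \ref{complex}.

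Thus the measure $\mu$ of Proposition \ref{padic} vanishes identically on no branch. By Lemma \ref{zeros}, $Z(\chi)\ne0$ for almost all $\chi$ of type $0$. This shows that $A(0)\ne0$. It also proves the last assertion, since for such $\chi$ the number $L(\half,\tilde\pi\otimes\chi^{-1})$ is the complex conjugate of $L(\half,\pi\otimes\chi)$. Finally put $\cL_\pi=\mu/(A(0)\cE)$ and $B_k=\Omega^{-ndk}A(k)/A(0)$.
\end{proof}

\begin{rmk}
No Gauss sum appears in Theorem \ref{interpolation}, and the periods have been absorbed into $\cL_\pi$. This is what lets us treat inhomogeneous relations between representations of different ranks.
\end{rmk}

\section{Independence of twisted central values.}\label{indep}

\subsection{The case of positive representations.}

\begin{theorem}\label{main}
Let $\pi_1,\ldots,\pi_m$ be pairwise non-isomorphic positive cuspidal representations of $\GL_{n_1}(\A),\ldots,\GL_{n_m}(\A)$. Let $P\in\C[X_1,\ldots,X_m]$ be non-zero. Then
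$$P\big(L(\half,\pi_1\otimes\eta),\ldots,L(\half,\pi_m\otimes\eta)\big)\ne0$$
for infinitely many Hecke characters $\eta$ of $F$ of finite order.
\end{theorem}
\begin{proof}
Suppose that the expression vanishes for almost all $\eta$. We first move this relation to the region of absolute convergence. We then let the conductor of $\eta$ grow, which isolates the terms of highest rank. Lastly we separate these terms by their Euler factors.

Let $S$ be the set of finite places of $F$ that lie above $p$, or at which $F/\Q$ or some $\pi_i$ is ramified. Let $H$ be the group of finite order characters $\eta$ with $\eta_v=1$ for all $v\in S$. Fix an unramified character $\chi_1$ of type $k>\max n_i$. We take $k$ so large that, for each $i$, the constant $B_k$ of $\pi_i$ is non-zero, the Euler product $L(\half,\pi_i\otimes\chi_1)$ converges absolutely, and the factors $\gamma(\half,\pi_{i,v}\otimes\chi_{1,v})$ for $v\mid\p$ are finite and non-zero.
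\medskip

\noindent{\it Moving the relation:} Fix $\eta\in H$. The representations $\pi_i\otimes\eta$ are positive and have the same constants $B_k$ as the $\pi_i$. For almost all $\chi$ of type $0$, the Euler factors of $\pi_i\otimes\eta\chi$ above $\p$ are trivial. Take the complex conjugate of our relation at $\eta\chi$. By Theorem \ref{interpolation}, it says that $\overline P(\cL_{\pi_1\otimes\eta},\ldots,\cL_{\pi_m\otimes\eta})$ vanishes at almost all characters of type $0$. By Lemma \ref{zeros}, applied after clearing denominators, it also vanishes at $\hat\chi_1$.

Let $\ff$ be the conductor of $\eta$. The functional equation gives
$$\cL_{\pi_i\otimes\eta}(\hat\chi_1)=b_i\,L^S(\half,\pi_i\otimes\eta\chi_1)\prod_{v\mid\ff}\varepsilon(\half,\pi_{i,v}\otimes\eta_v\chi_{1,v})^{-1},$$
with $b_i\ne0$ independent of $\eta\in H$. At $v\mid\ff$ the representation $\pi_i\otimes\chi_1$ and the additive character are unramified. So the last product equals $\omega_{\pi_i}(\ff)^{-1}x(\eta)^{n_i}$, where
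$$x(\eta)=\chi_1(\Nm_{F/K}\ff)^{-1}\prod_{v\mid\ff}\varepsilon(\half,\eta_v)^{-1},\qquad|x(\eta)|=(\Nm\ff)^{k/2}.$$

To each monomial $\prod X_i^{e_i}$ that occurs in $P$, attach the isobaric sum $\Psi$ in which $\pi_i$ has multiplicity $e_i$. Let $n_\Psi=\sum e_in_i$ be its rank, and let $t_{\Psi,v}$ be its Satake parameter at $v\notin S$. Put
$$D_{\Psi,v}(T)=\det\big(1-T\,\chi_1(\Nm_{F/K}v)(\Nm v)^{-1/2}\,t_{\Psi,v}\big)^{-1}.$$
We have shown that, with constants $b_\Psi\ne0$,
\begin{equation}\label{relation}
\sum_\Psi b_\Psi\,\omega_\Psi(\ff)^{-1}x(\eta)^{n_\Psi}\prod_{v\notin S,\ v\nmid\ff}D_{\Psi,v}(\eta(v))=0\qquad\mbox{for all }\eta\in H.
\end{equation}
Let $\Psi_0,\ldots,\Psi_l$ be those $\Psi$ whose rank is maximal.
\medskip

\noindent{\it Passing to the limit:} Let $\theta=(\theta_v)_{v\notin S}$ be a family of roots of unity, and let $u=(u_0,\ldots,u_l)$ be complex numbers of modulus $1$. Call $(\theta,u)$ a {\it limit} if there is a sequence $\eta_j\in H$, with conductors $\ff_j\ne(1)$, such that:
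\begin{itemize}
\item for each $v\notin S$ we have $v\nmid\ff_j$ and $\eta_j(v)=\theta_v$ when $j$ is large;
\item $\omega_{\Psi_a}(\ff_j)^{-1}\to u_a$ for $a=0,\ldots,l$.
\end{itemize}
For such a sequence $\Nm\ff_j\to\infty$. Divide \eqref{relation} by the highest power of $x(\eta_j)$ and use absolute convergence. We find that every limit satisfies
\begin{equation}\label{limit}
\sum_{a=0}^l b_{\Psi_a}\,u_a\prod_{v\notin S}D_{\Psi_a,v}(\theta_v)=0 .
\end{equation}

Any finite set of local characters of finite order, at distinct places, comes from a Hecke character of finite order \cite[Ch.~X, Theorem 5]{AT}. By compactness, every $\theta$ therefore occurs in some limit. Also the componentwise product of two limits is a limit. Indeed, after passing to a subsequence of the second sequence we may assume that the two $j$-th conductors are coprime, and we then multiply the characters.
\medskip

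\noindent{\it Separating the terms:} Distinct isobaric sums have different Satake parameters at infinitely many places \cite{JS}. So we can choose distinct places $v_1,\ldots,v_l\notin S$ with $D_{\Psi_0,v_c}\ne D_{\Psi_c,v_c}$ for $c=1,\ldots,l$. For a limit $(\theta,u)$ with $\theta_v=1$ for all $v\ne v_c$, put
$$y_{a,c}=u_a\,D_{\Psi_a,v_c}(\theta_{v_c})/D_{\Psi_a,v_c}(1).$$

We claim that this limit can be chosen so that $y_{0,c}\ne y_{c,c}$. Let $R(T)$ be the constant multiple of $D_{\Psi_0,v_c}/D_{\Psi_c,v_c}$ with $R(1)=1$. If the claim fails, then $R(\theta_{v_c})=u_c/u_0$ for every such limit. Applying this to a limit and to its square, we get $R(T^2)=R(T)^2$ at all roots of unity, and hence identically. As $R$ has no zero or pole at $0$, its power series at $0$ must then be $1$. Both functions $D$ take the value $1$ at $0$, so they are equal. This contradicts the choice of $v_c$, and the claim follows.

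Fix such a limit for each $c$, and fix also a limit $(1,u')$. For $J\subset\{1,\ldots,l\}$, multiply $(1,u')$ by the chosen limits for $c\in J$. Then \eqref{limit} becomes
$$\sum_{a=0}^l\beta_a\prod_{c\in J}y_{a,c}=0,\qquad\mbox{where}\quad\beta_a=b_{\Psi_a}u'_a\prod_{v\notin S}D_{\Psi_a,v}(1)\ne0 .$$
A linear combination of these identities gives
$$\sum_{a=0}^l\beta_a\prod_{c=1}^l(y_{a,c}-y_{c,c})=0 .$$
The terms with $a\ge1$ vanish and the term with $a=0$ does not. This contradiction proves the theorem.
\end{proof}

\subsection{The case of cohomological representations.}

For every integer $\kappa$ there is a Hecke character $\psi$ of $K$ with $\psi_\infty(z)=(z/|z|)^\kappa$. We say that $\psi$ {\it dominates} a cohomological representation $\pi$ if all the integers $\kappa+2a_{\sigma,i}$ are odd and positive, that is, if $\pi\otimes\psi$ is positive. Finitely many representations of the same parity are dominated by $\psi$ as soon as $\kappa$ is large and of the opposite parity.

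\begin{cor}\label{determination}
Let $\pi_1,\ldots,\pi_m$ be pairwise non-isomorphic cohomological cuspidal representations over $F$, of arbitrary ranks and of the same parity. Let $\psi$ dominate them. Then the functions $\eta\mapsto L(\half,\pi_i\otimes\psi\eta)$ are algebraically independent over $\C$ on every cofinite set of finite order Hecke characters of $F$.

In particular, let $\pi$ and $\pi'$ be cohomological cuspidal representations dominated by $\psi$. Suppose that for some constant $c$ we have
$$L(\half,\pi\otimes\psi\eta)=c\,L(\half,\pi'\otimes\psi\eta)$$
for almost all $\eta$ of finite order. Then $\pi$ and $\pi'$ have the same rank, $\pi\cong\pi'$, and $c=1$.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to the representations $\pi_i\otimes\psi$. For the second statement, take first $P=X_1-cX_2$ and then $P=X_1$.
\end{proof}

\noindent{\bf Example:} Let $\pi_1,\ldots,\pi_m$ be distinct unitary normalizations of regular algebraic cuspidal representations over $\Q$, whose motivic weights have the same parity. Choose $K$ ramified at a prime at which all the $\pi_i$ are unramified. By \cite[Ch.~3]{AC}, the base changes $\pi_{i,K}$ are cuspidal, cohomological and pairwise non-isomorphic.

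Let $\psi$ dominate them, with $\kappa\ge1$. Each character $\psi\eta$ corresponds to a holomorphic newform $g$ of weight $\kappa+1$ with complex multiplication by $K$, and $L(s,\pi_{i,K}\otimes\psi\eta)=L(s,\pi_i\times g)$. So the central values $L(\half,\pi_i\times g)$ are algebraically independent as functions of a CM newform $g$ of this one weight.

For instance, let $A$ be an elliptic curve over $\Q$ without complex multiplication. Its symmetric powers are cuspidal automorphic by \cite{NT}. We conclude that
$$L(\half,A\times g),\quad L(\half,\Sym^3A\times g),\quad\ldots,\quad L(\half,\Sym^{2m-1}A\times g)$$
satisfy no polynomial relation as $g$ runs over the newforms of any fixed odd weight at least $2m+1$.

\begin{rmk}
Our results do not cover every case of the question of Luo and Ramakrishnan. If the exponents $a_{\sigma,i}$ have both signs, then $\psi$ must have infinite order. This happens for base changes from $\Q$ of rank at least $2$, so we prove nothing about their twists by Dirichlet characters alone. The argument also does not compare representations of opposite parity, since $\half$ is never critical for the twists of both by the same $\psi$. Nor does it apply to representations that are not cohomological.
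\end{rmk}

\end{document}
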